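\documentclass{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm}

\newtheorem*{theorem*}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[theorem]{Remark}

\newcommand{\Hol}{\operatorname{Hol}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Real}{\mathbb{R}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\tM}{\widetilde M}
\newcommand{\eps}{\varepsilon}
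\renewcommand{\d}{\mathrm{d}}

\begin{document}

\title{Holonomy and Lyapunov exponents in pinched negative curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be a closed Riemannian manifold of dimension at least three with strictly $1/4$-pinched negative curvature. We determine the holonomy of the Kanai connection, the canonical connection on the contact distribution of the unit tangent bundle. Unless the curvature is constant, it is Zariski dense in the full linear group of the unstable space. From this we derive the main result: for every such metric of non-constant curvature, the geodesic flow has simple Lyapunov spectrum with respect to the Liouville measure and all other Gibbs measures. This was previously known for generic metrics. As a further application we show that an Anosov splitting of class $C^2$ forces the curvature of $M$ to be constant.

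\medskip

{\bf Keywords}: holonomy; Kanai connection; geodesic flow; Lyapunov exponents; horospherical foliation; rigidity

\medskip

{\bf AMS Mathematics Subject Classification 2020:} 37D40; 53C29; 37H15; 53C24
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

By theorems of Guivarc'h and Raugi \cite{GR} and of Gol'dsheid and Margulis \cite{GM}, a product of independent random matrices has pairwise distinct Lyapunov exponents as soon as the matrices generate a Zariski dense group. Much less is known about the derivative of a given smooth flow. Consider the geodesic flow of a closed manifold $M$ of dimension $m+1\ge3$ with strictly $1/4$-pinched negative curvature. For each ergodic measure it has $m$ positive exponents, and in constant curvature they are equal. Butler \cite{Butler} proved that if \emph{all} of them coincide for the Liouville measure, then the curvature is constant. Mitsutani \cite{Mit} proved that they are pairwise distinct for an \emph{open and dense set} of such metrics, by perturbing the metric until the criterion of Bonatti, Avila and Viana \cite{BV,AV07} applies. To our knowledge, it has remained open for $m\ge3$ which metrics have a multiple exponent. We show that only the obvious ones do.

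\begin{theorem*}
Let $M$ be a closed connected Riemannian manifold of dimension at least three with strictly $1/4$-pinched negative curvature. Then either the curvature is constant, or the geodesic flow has simple Lyapunov spectrum with respect to every Gibbs measure.
\end{theorem*}

Here a Gibbs measure is the equilibrium state of a H\"older potential. Examples are the Liouville measure and the measure of maximal entropy.

Our approach is taken from the work of Galaev, Leistner and Leitner \cite{GLL} on pseudo-Hermitian manifolds. They study a structure on a contact distribution through the holonomy of its canonical horizontal connection, extended along the Reeb field. The Bianchi identity then leaves two options when the torsion is non-zero: the holonomy algebra contains $\mathfrak{su}(m)$, or the space is locally sub-symmetric. A geodesic flow carries a structure of the same kind in split signature, with $\gl(m,\Real)$ in place of $\fu(m)$, and we prove the corresponding alternative. The computations of \cite{GLL} do not carry over, because the connection is now merely continuous and has no curvature tensor.

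In Section \ref{secPrelim} we recall this connection, which is due to Kanai \cite{Kanai}, and the affine charts that it defines on the sphere at infinity. In Section \ref{secHol} we consider its holonomy. The differentials of the transition maps between the charts lie in the holonomy group, and this fact replaces the Bianchi identity. If the holonomy algebra has no element of rank one, it is an elliptic system, so the Anosov splitting is smooth. For conformal holonomy, arguments of this type appear in \cite{Yue,Sad,Butler}. Section \ref{secClass} contains the classification (Theorem \ref{thHol}):
\begin{itemize}
\item[1.] either the curvature is constant,
\item[2.] or the holonomy group is Zariski dense in $\GL(m,\Real)$.
\end{itemize}
The analogous problem for Levi-Civita transport along geodesics is Brin's pinching conjecture on frame flows, recently proved by Zhang and Zhang \cite{ZZ}. That cocycle is isometric and gives no information on exponents.

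In Section \ref{secLyap} we prove the theorem stated above (Theorem \ref{thLyap}). The criterion of \cite{BV,AV07} does not apply directly, since it presupposes a closed orbit with simple spectrum. Instead we show that the Lie algebras generated by the stable and by the unstable parallel transports span a Lie algebra. The proof rests on Ledrappier's invariance principle \cite{Led} and on an estimate for the holonomy of long thin rectangles.

In Section \ref{secC2} we turn to the conjecture that a closed negatively curved manifold with $C^2$ Anosov splitting is locally symmetric. For surfaces this is a theorem of Ghys \cite{Ghys} and Hurder and Katok \cite{HK}. In higher dimensions it is known for $C^\infty$ splittings, by \cite{Kanai,FK,BFL} together with \cite{BCG}, and for a finite order of differentiability that exceeds two and depends on the pinching \cite{Has92}. Consequences of the $C^2$ hypothesis for the entropy were obtained by Hamenst\"adt \cite{Ham}. We prove the conjecture for all strictly $1/4$-pinched manifolds (Theorem \ref{thC2}).

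The pinching is used throughout, and we make no claim without it. The theorem above fails for weak $1/4$-pinching, as complex hyperbolic manifolds show.

\section{Preliminaries on pinched geodesic flows}\label{secPrelim}

\subsection{The Kanai connection}
Throughout, $M$ is a closed connected $C^\infty$ Riemannian manifold of dimension $m+1\ge3$ with
\begin{equation}\label{pinch}
-b^2\le\sec\le-a^2,\qquad 0<a\le b<2a.
\end{equation}
The geodesic flow $\varphi_t$ on the unit tangent bundle $SM$ is generated by the Reeb field $\xi$ of the canonical contact form $\theta$. The distribution $\D=\ker\theta$ is the sum of the unstable and stable bundles $E^u$ and $E^s$. They are Lagrangian, so $\d\theta$ identifies $E^s$ with the dual of $E^u$. Comparison of Jacobi fields gives
\begin{equation}\label{rates}
C^{-1}e^{at}|X|\le|\d\varphi_tX|\le Ce^{bt}|X|\qquad\text{for } X\in E^u,\ t\ge0,
\end{equation}
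and the same holds for $\varphi_{-t}$ on $E^s$. We denote the strong foliations by $W^u,W^s$ and the weak ones by $W^{cu},W^{cs}$. Their leaves are uniformly smooth. The ball of radius $r$ about $p$ in $W^s(p)$ is written $W^s_r(p)$, and similarly for $W^u$. Since $b<2a$, the bundles $E^u$ and $E^s$ are of class $C^1$, see \cite{HP,Has94}.

The \emph{Kanai connection} $\nabla$ is the connection on $SM$ for which $\xi$, $\d\theta$, $E^u$ and $E^s$ are parallel and
\[
\nabla_\xi=\mathcal L_\xi,\qquad \nabla_YX=[Y,X]^u,\qquad \nabla_XY=[X,Y]^s\qquad\text{for } X\in\Gamma(E^u),\ Y\in\Gamma(E^s).
\]
It is flow-invariant, has continuous coefficients, and its torsion is $\d\theta\otimes\xi$. In the language of \cite{GLL} it is the adapted connection of the neutral metric $\d\theta(\cdot,I\cdot)$ on $\D$, where $I=1$ on $E^u$ and $I=-1$ on $E^s$. Unless stated otherwise, parallel transport refers to $E^u$.

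Along $W^{cs}$, the connection on $E^u\cong TSM/TW^{cs}$ is the Bott connection of this foliation. Along $W^{cu}$ it is dual to the Bott connection of $W^{cu}$. Hence it is flat along weak leaves. Let $\tM$ be the universal cover of $M$. The weak leaves in $S\tM$ are simply connected, so two points $p,q$ of such a leaf determine a parallel transport
\[
\tau_{qp}:E^u_p\longrightarrow E^u_q.
\]
We will use the following properties.
\begin{itemize}
\item[(P1)] Transport along an orbit is $\d\varphi_t$, and $\d\varphi_t\circ\tau_{qp}=\tau_{\varphi_tq,\varphi_tp}\circ\d\varphi_t$.
\item[(P2)] The map between two unstable leaves obtained by sliding along $W^{cs}$ is $C^1$, and its differential is $\tau$.
\item[(P3)] In a $C^1$ frame, transport along a short curve of length $\ell$ has matrix $1+O(\ell)$.
\end{itemize}

\subsection{Affine charts at infinity}
By \eqref{rates} and $b<2a$, the linearization theorem \cite[Proposition 4.1]{Sad} applies to $\varphi_{-t_0}$ and $W^u$ for large $t_0$. It provides $C^\infty$ diffeomorphisms $H_p:E^u_p\to W^u(p)$, depending continuously on $p$ in the $C^\infty$ topology, such that
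\[
H_p(0)=p,\qquad \d_0H_p=1,\qquad \varphi_t\circ H_p=H_{\varphi_tp}\circ\d\varphi_t\quad\text{for } t\in t_0\mathbb Z.
\]
Their differentials are parallel transports,
\begin{equation}\label{dH}
\d_xH_p=\tau_{H_p(x),p}.
\end{equation}
Indeed, the endomorphism $\Delta(p,x)=\tau_{p,H_p(x)}\circ\d_xH_p-1$ is $O(|x|)$ for small $x$, and $\d\varphi_t$ conjugates $\Delta(\varphi_{-t}p,\d\varphi_{-t}x)$ to $\Delta(p,x)$. Therefore $|\Delta(p,x)|\le Ce^{(b-a)t}e^{-at}|x|$ for large $t\in t_0\mathbb N$, and this tends to zero.

Let $\partial\cong S^m$ be the boundary at infinity of $\tM$, and let $p^\pm\in\partial$ be the end points of the geodesic defined by $p\in S\tM$. The leaves of $W^{cs}$ and $W^{cu}$ are the level sets of $p^+$ and $p^-$, respectively. We have homeomorphisms and transition maps
\[
\chi_p:E^u_p\longrightarrow\partial\setminus\{p^-\},\quad \chi_p(x)=H_p(x)^+,\qquad\quad \psi_{qp}=\chi_q^{-1}\circ\chi_p.
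\]
From (P2) and \eqref{dH} we obtain the following.

\begin{lem}\label{lemCharts}
The map $\psi_{qp}$ is a $C^1$ diffeomorphism between open sets. Its differential at $x$ is the parallel transport from $p$ to $q$ along $W^u(p)$, then $W^{cs}(H_p(x))$, then $W^u(q)$. If $p^-\ne q^-$, then $\psi_{qp}$ is defined away from the point $x_0=\chi_p^{-1}(q^-)$, and
\begin{equation}\label{limit}
\lim_{x\to\infty}\psi_{qp}(x)=y_0:=\chi_q^{-1}(p^-).
\end{equation}
\end{lem}

\subsection{A regularity lemma}
The next statement is a standard consequence of elliptic theory.

\begin{lem}\label{lemReg}
Let $\mathcal O\subset\Hom(\Real^m,\Real^k)$ be a closed smooth submanifold whose tangent spaces contain no map of rank one. Then every $C^1$ map $w$ from an open subset of $\Real^m$ to $\Real^k$ with $\d w\in\mathcal O$ is $C^\infty$. For a family of such maps with bounded and equicontinuous differentials, the derivatives of each order are locally uniformly bounded.
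\end{lem}

\begin{proof}
Near $A\in\mathcal O$ write $\mathcal O=\{F=0\}$, where $F$ is smooth with values in $\Hom(\Real^m,\Real^k)$ and $\d_AF$ is the orthogonal projection onto the normal space. By assumption there is $c>0$ with $\langle\d_BF(Z),Z\rangle\ge c|Z|^2$ for all $Z$ of rank one and all $B$ near $A$. This is the Legendre--Hadamard condition. On a ball where $\d w$ stays near $A$ we have $\operatorname{div}F(\d w)=0$. So the difference quotients of $w$ are uniformly bounded weak solutions of linear systems in divergence form whose coefficients are equicontinuous and satisfy this condition. The interior estimates for such systems \cite[Chapter 5]{GiM} bound them in a H\"older norm. Hence $\d w$ and the coefficients are H\"older continuous, and repeated use of the Schauder estimates bounds all derivatives.
\end{proof}

\section{Holonomy}\label{secHol}

\subsection{The holonomy group}
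We call a curve \emph{admissible} if it consists of finitely many $C^1$ arcs, each contained in a weak stable or a weak unstable leaf. Let $\Hol_p(\nabla)\subset\GL(E^u_p)$ be the group of parallel transports along admissible loops in $SM$ at $p$. We denote its Zariski closure by $G$, and we call the Lie algebra $\g$ of $G$ the \emph{holonomy algebra}. Any two points are joined by an admissible curve, so up to conjugation these objects do not depend on $p$. We use the same letter for a point and for a lift of it to $S\tM$.

\begin{lem}\label{lemCover}
Parallel transport along an admissible loop in $S\tM$ lies in the identity component $G^0$ of the Lie group $G$.
\end{lem}

\begin{proof}
Consider all maps $E^u_p\to E^u_q$ given by an element of $G$ followed by transport along an admissible curve. They form a continuous principal $G$-bundle over $S\tM$, local sections being given by transport along an unstable and then a weak stable arc. Its quotient by $G^0$ is a covering of $S\tM\simeq S^m$. This covering is trivial because $m\ge2$, and parallel transport lifts admissible curves to it continuously.
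\end{proof}

Consequently, a $\g$-invariant subspace of any tensor power of $E^u_p$ or its dual extends to a subbundle over $S\tM$ that is parallel along admissible curves.

\subsection{Irreducibility}
The proof of the first part of the next proposition is a simple case of Foulon's argument on foliations of spheres \cite{Foulon}, which is used in a similar way in \cite{Butler}.

\begin{prop}\label{propIrr}
The holonomy algebra acts irreducibly on $E^u_p$. If $m\ge4$, it does not preserve the line spanned by a symplectic form.
\end{prop}

\begin{proof}
Choose $q$ with $q^-\ne p^-$ and put $\psi=\psi_{qp}$. Let $F_p\ne0$ be an invariant subspace, and extend it to a parallel subbundle $F$. By Lemma \ref{lemCharts}, $\d_x\psi(F_p)=F_q$ for all $x$. So $\psi$ maps any line that has direction in $F_p$ and misses $x_0$ into a coset of $F_q$. By \eqref{limit} this coset is $y_0+F_q$. Such lines cover a dense set, and the image of $\psi$ is open. Hence $F_q=E^u_q$.

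Suppose that $m\ge4$ and that $\g$ preserves the line spanned by a symplectic form $\Omega_p$. In the same way we get $\psi^*\Omega_q=c\,\Omega_p$ with a constant symplectic form $\Omega_q$ and a continuous function $c$. The pull-back of a closed form by a $C^1$ map is closed as a distribution, so $\d c\wedge\Omega_p=0$. Since $m\ge4$, this gives $\d c=0$. Thus $\psi$ has constant non-zero Jacobian. But by \eqref{limit} it maps the exterior of a large ball injectively into a bounded set, which is a contradiction.
\end{proof}

\subsection{Holonomy algebras without elements of rank one}

\begin{prop}\label{propEll}
If $\g$ contains no endomorphism of rank one, then $M$ has constant curvature.
\end{prop}

\begin{proof}
The tangent spaces of $G$ are translates of $\g$, so Lemma \ref{lemReg} applies to $G$, or more precisely to a neighbourhood in $G$ of any compact subset, which is all that its proof uses. For $q\in W^{cs}(p)$ close to $p$, the maps $\psi_{pq}\circ\tau_{qp}$ are defined on a fixed ball in $E^u_p$. By Lemma \ref{lemCharts}, their differentials lie in a compact subset of $G$ and are equicontinuous. Hence these maps are uniformly smooth.

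Consider the map $z\mapsto\chi_p^{-1}(z^+)$ on a neighbourhood of $p$ in $S\tM$. It is constant along $W^{cs}$. On $W^u(q)$ it equals $\psi_{pq}\circ H_q^{-1}$, so it is uniformly smooth along $W^u$. By Journ\'e's lemma \cite{Journe}, a function that is uniformly smooth along two transverse foliations with uniformly smooth leaves is smooth. Our map is therefore a smooth submersion whose fibres are the local leaves of $W^{cs}$. Thus $E^s=TW^{cs}\cap\D$ is smooth, and so is its image $E^u$ under the flip $v\mapsto-v$.

By Benoist, Foulon and Labourie \cite{BFL}, a geodesic flow in negative curvature with smooth splitting is smoothly conjugate to the geodesic flow of a negatively curved locally symmetric space. By Besson, Courtois and Gallot \cite{BCG}, in dimension at least three the two manifolds are then isometric. Finally, \eqref{pinch} excludes the symmetric spaces of non-constant curvature.
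\end{proof}

\begin{rem}
For a $C^2$ map $\psi$ with $\d\psi\in G$, the symmetry of second derivatives says that $(\d\psi)^{-1}\d^2\psi$ lies in the first prolongation of $\g$. For our transition maps this is an integrated form of the Bianchi identity $R(X,Y)X'=R(X',Y)X$, where $X,X'\in E^u$ and $Y\in E^s$. The condition $\d\psi\in G$ keeps its meaning when the curvature $R$ does not exist.
\end{rem}

\section{Classification of the holonomy}\label{secClass}

\begin{theorem}\label{thHol}
Let $M$ be a closed connected Riemannian manifold of dimension $m+1\ge3$ with strictly $1/4$-pinched negative curvature. If the curvature is not constant, then $\Hol_p(\nabla)$ is Zariski dense in $\GL(E^u_p)$.
\end{theorem}

\begin{proof}
By Propositions \ref{propIrr} and \ref{propEll}, the algebra $\g$ is irreducible and contains an element of rank one. Such an element commutes with no complex structure, so $\g\otimes\mathbb C$ is irreducible on $\mathbb C^m$. By a theorem of Cartan, proved in \cite{GQS}, an irreducible subalgebra of $\gl(m,\mathbb C)$ that contains an element of rank one is $\gl(m,\mathbb C)$, $\fsl(m,\mathbb C)$, or the symplectic or conformally symplectic algebra of a symplectic form.

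For $m=2$ the last two algebras coincide with the first two. For $m\ge4$ they preserve exactly one line of $2$-forms. This line is then invariant under complex conjugation, so it is spanned by a real symplectic form, contrary to Proposition \ref{propIrr}. Hence $\fsl(m,\Real)\subset\g$. Transport along a closed orbit has determinant of modulus greater than one, and $G$ has finitely many components. It follows that $\g=\gl(m,\Real)$.
\end{proof}

The \emph{horizontal holonomy group} is defined by the loops that consist of arcs in strong leaves. It is related to $\Hol_p(\nabla)$ as in \cite[Section 3]{GLL}.

\begin{cor}
If the curvature is not constant, then the Zariski closure of the horizontal holonomy group has Lie algebra $\fsl(m,\Real)$ or $\gl(m,\Real)$.
\end{cor}

\begin{proof}
By flatness and (P1), an admissible loop $\gamma$ has the same parallel transport as a chain of strong arcs followed by an orbit segment of duration $\int_\gamma\theta$. This integral vanishes if $\gamma$ is a commutator. So the horizontal holonomy group contains the commutator subgroup of $\Hol_p(\nabla)$, which is Zariski dense in $\operatorname{SL}(m,\Real)$.
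\end{proof}

\section{The Lyapunov spectrum}\label{secLyap}

Let $\mu$ be a Gibbs measure. It is ergodic, and in the Hopf coordinates $(p^-,p^+,t)$ its lift to $S\tM$ is equivalent to
\begin{equation}\label{product}
\nu^-\otimes\nu^+\otimes\d t,
\end{equation}
where $\nu^\pm$ are non-atomic measures of full support on $\partial$, see \cite{PPS}. On a stable leaf, ``almost every $y$'' refers to $\nu^-$ and the coordinate $y^-$. On an unstable leaf it refers to $\nu^+$. Let
\[
E^u=E_1\oplus\dots\oplus E_l,\qquad \lambda_1<\dots<\lambda_l,\qquad m_i=\dim E_i,
\]
be the Oseledets splitting with its exponents. The other exponents of the flow are $0$ and the $-\lambda_i$, with multiplicities $1$ and $m_i$.

\subsection{The algebraic hull}
We recall Zimmer's algebraic hull \cite[Section 9.2]{Zim}. There are a real algebraic group $L\subset\GL(m,\Real)$ and a measurable frame of $E^u$, defined on a flow-invariant set of full measure, such that the matrices $A_t(p)$ of $\d\varphi_t$ lie in $L$, and no frame reduces them to a proper algebraic subgroup of $L$. As $\Real$ is amenable, so is $L$. Moreover:
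\begin{itemize}
\item[(H)] If $L$ acts algebraically on a real variety $V$, and $s:SM\to V$ is measurable with $s(\varphi_tp)=A_t(p)s(p)$, then $s$ is almost everywhere equal to one fixed point of $L$.
\end{itemize}
Indeed, the orbits of $L$ are locally closed, so by ergodicity $s$ takes values in a single orbit. It then reduces the cocycle to a stabilizer, which must be $L$.

We fix such a frame. By (H) we may assume that the $E_i$ correspond to the summands of $\Real^m=\bigoplus\Real^{m_i}$ and that $L\subset D:=\prod\GL(m_i,\Real)$. Then
\[
\gl(m,\Real)=\fn^-\oplus\mathfrak d\oplus\fn^+,\qquad \fn^-=\bigoplus_{i<j}\Hom(\Real^{m_j},\Real^{m_i}),\quad \fn^+=\bigoplus_{i>j}\Hom(\Real^{m_j},\Real^{m_i}),
\]
where $\mathfrak d$ is the Lie algebra of $D$. We put $N^\pm=1+\fn^\pm$ and denote the Lie algebra of $L$ by $\fl$. The main result is the following.

\begin{theorem}\label{thLyap}
Let $M$ be as in Theorem \ref{thHol}, of non-constant curvature, and let $\mu$ be a Gibbs measure. Then $m_i=1$ for all $i$, and $L$ contains all positive diagonal matrices.
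\end{theorem}

The proof occupies the rest of this section.

\subsection{The groups $G^s$ and $G^u$}
For $p,q$ on a common weak leaf, let $h(p,q)$ be the matrix of $\tau_{pq}$. By (P1),
\begin{equation}\label{equiv}
h(\varphi_tp,\varphi_{t'}q)=A_t(p)\,h(p,q)\,A_{t'}(q)^{-1}.
\end{equation}
The next two lemmas adapt arguments that are familiar from measure rigidity, compare \cite{EM}.

\begin{lem}\label{lemGs}
There is an algebraic group $G^s\supset L$ such that for almost every $p$:
\begin{itemize}
\item[1.] $h(p,y)\in G^s$ for almost every $y\in W^s(p)$;
\item[2.] for each $r>0$, a polynomial that vanishes on $h(p,y)L$ for almost every $y\in W^s_r(p)$ vanishes on $G^s$.
\end{itemize}
\end{lem}

\begin{proof}
The polynomials described in the second statement form an ideal, which increases as $r$ decreases. It is therefore equal to an ideal $I(p)$ for all small $r$. By \eqref{equiv}, the part of $I(p)$ of degree at most $d$ defines an equivariant map to a Grassmannian. By (H), the zero set $Z\subset\GL(m,\Real)$ of $I(p)$ is independent of $p$ almost everywhere, and $LZL=Z$.

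For some $r$, the points $p$ such that $h(p,y)\in Z$ for almost all $y\in W^s_r(p)$ form a set of positive measure. Almost every forward orbit visits it at arbitrarily large times. Since the flow contracts $W^s$, equation \eqref{equiv} gives $h(p,y)\in Z$ for almost all $y$ in the whole leaf.

Now the identity $h(p,y)h(y,y')=h(p,y')$ shows that $h(p,y)Z\subset Z$ for almost all $p$ and $y$. The set $G^s=\{g\mid gZ\subset Z\}$ is Zariski closed. It is a group, because $gZ\subset Z$ implies $gZ=Z$ by the descending chain condition. It contains $L$ and almost all $h(p,y)$, so it contains $Z$. As $Z$ is non-empty and $G^sZ=Z$, we get $Z=G^s$.
\end{proof}

\begin{lem}\label{lemLed}
We have $G^s=U^-L$, where $U^-=G^s\cap N^-$.
\end{lem}

\begin{proof}
It suffices to show that $G^s\subset N^-L$. By (P1) and (P3), stable transport preserves forward growth rates, and hence the flag $V_i=E_1\oplus\dots\oplus E_i$. So $h(p,y)\in N^-D$. Its $D$-component is the induced transport on $\bigoplus V_i/V_{i-1}$, and we must show that it lies in $L$.

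Let $f=\varphi_1$. By the construction of \cite{LS} there is a measurable partition $\mathcal P$ such that almost every atom $\mathcal P(p)$ is a neighbourhood of $p$ in $W^s(p)$ of uniformly bounded diameter, $f(\mathcal P(p))\subset\mathcal P(fp)$, and the iterates of $\mathcal P$ generate. Ledrappier's theorem \cite{Led}, see also \cite[Theorem B]{AV10}, applies to such a partition. It states that if a bounded linear cocycle over $f$, with bounded inverse, is constant on the atoms and has a single exponent, then every invariant measurable family of probability measures on projective space is essentially constant on the atoms.

Choose measurably one point in each atom and orthonormal bases of the spaces $V_i/V_{i-1}$ at this point, and extend them over the atom by stable transport. In these bases $\d f$ induces a cocycle $B$ with values in a compact subset of $D$ that is constant on the atoms. Its $i$-th block has the single exponent $\lambda_i$.

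By Chevalley's theorem, $L$ is the stabilizer of a line in an algebraic representation $V$ of $D$. Together with our fixed frame, this line defines a $B$-invariant measurable field of lines in $V$. Decompose $V$ into the eigenspaces $V^c$ of the central element $\operatorname{diag}(\lambda_i1_{m_i})$ of $\mathfrak d$. The $i$-th block of the $k$-th iterate of $B$ is $e^{k\lambda_i}$ times a matrix which, like its inverse, has norm $e^{o(k)}$. So $B$ has the single exponent $c$ on $V^c$. An invariant line has equal forward and backward exponents, and therefore lies in one $V^c$.

By Ledrappier's theorem the line field is essentially constant on atoms. This means that $h(p,y)\in N^-L$ for almost all $y\in\mathcal P(p)$, and Lemma \ref{lemGs} gives $G^s\subset N^-L$.
\end{proof}

Reversing time, we obtain a group $G^u=U^+L$ with $U^+\subset N^+$ and the same properties for unstable leaves. The groups $U^\pm$ are unipotent and algebraic, so $U^\pm=\exp\fu^\pm$ for subalgebras $\fu^\pm\subset\fn^\pm$.

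\subsection{Long thin rectangles}
For $x\in W^u(p)$ and $y\in W^s(p)$ close to $p$, let $z$ be the point of $W^u(y)\cap W^{cs}(x)$, and let
\[
\Theta(p,x,y)=\tau_{px}\,\tau_{xz}\,\tau_{zy}\,\tau_{yp}\in\GL(E^u_p)
\]
be the holonomy of the resulting rectangle. The following estimate does not involve the measure.

\begin{lem}\label{lemRect}
For every $a'<a$ there are $r,C>0$ with the following property. Let $T\ge1$, $x\in W^u_r(p)$ and $y\in\varphi_T(W^s_r(\varphi_{-T}p))$. Then $\Theta(p,x,y)$ is a product of at most $T+3$ factors of the form
\[
1+\d\varphi_t\circ\eps\circ\d\varphi_{-t},\qquad 0\le t\le T,\quad \eps\in\End(E^u_{\varphi_{-t}p}),\quad |\eps|\le Ce^{-a'T}.
\]
\end{lem}

\begin{proof}
We may assume $a'>0$. Put $\kappa=a'/a$, $J=\lceil T\rceil$ and $t_j=jT/J$, and let $p_j,x_j,y_j,z_j$ be the images of the four corners under $\varphi_{-t_j}$. The unstable sides of the $j$-th rectangle have length $O(r\alpha_j)$, and the other two have length $O(r\beta_j)$, where
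\[
\alpha_j=e^{-at_j},\qquad \beta_j=e^{-a(T-t_j)},\qquad \alpha_j\beta_j^\kappa\le e^{-a'T}.
\]
Around each $p_j$ choose a smooth chart, with uniform bounds, in which the local unstable leaves are graphs over a ball in $\Real^m$. Trivialize $E^u$ by projection to $\Real^m$. For $q$ near $p_{j+1}$ let $B_j(q)$ be the matrix of $\d\varphi_{T/J}$ on $E^u_q$. It is a uniformly smooth function of the pair $(q,E^u_q)$. We write $B_j^p=B_j(p_{j+1})$, and likewise for $x,y,z$.

We first claim that
\begin{equation}\label{second}
B_j^z-B_j^x-B_j^y+B_j^p=O(e^{-a'T}).
\end{equation}
Let $\gamma_0,\gamma_1$ be the functions whose graphs are the unstable leaves of $p_{j+1}$ and $y_{j+1}$. Since $E^u$ is $C^1$, Gronwall's inequality gives $\|\gamma_1-\gamma_0\|_{C^0}=O(\beta_j)$. All derivatives of $\gamma_0,\gamma_1$ are uniformly bounded, so interpolation yields $\|\gamma_1-\gamma_0\|_{C^2}=O(\beta_j^\kappa)$. Hence the restrictions $\Phi_0,\Phi_1$ of $B_j$ to the two leaves, viewed as functions on the ball, are bounded in $C^2$ and differ by $O(\beta_j^\kappa)$ in $C^1$.

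Let $\pi$ be the map from the first leaf to the second along $W^{cs}$. By (P2) and (P3), it differs from the identity by $O(\beta_j)$ in $C^1$. Thus $\Phi_1\circ\pi-\Phi_0$ is $O(\beta_j^\kappa)$ in $C^1$. The left-hand side of \eqref{second} is the difference of its values at $x_{j+1}$ and $p_{j+1}$, so it is $O(\alpha_j\beta_j^\kappa)$. This proves the claim.

Let $U_j=1+O(\alpha_j)$ and $S_j=1+O(\beta_j)$ be the matrices of $\tau_{x_jp_j}$ and $\tau_{y_jp_j}$, and put $C_j=U_jS_j$. By (P1),
\[
B_j^x=U_jB_j^pU_{j+1}^{-1},\qquad B_j^y=S_jB_j^pS_{j+1}^{-1}.
\]
Using $B_j^y-B_j^p=O(\beta_j)$ and \eqref{second}, we find
\[
C_jB_j^pC_{j+1}^{-1}=B_j^x+U_j(B_j^y-B_j^p)U_{j+1}^{-1}=B_j^z+O(e^{-a'T}).
\]
Therefore $C_j^{-1}B_j^zC_{j+1}=(1+\eps_j)B_j^p$ with $\eps_j=O(e^{-a'T})$. Expressing $\tau_{zy}$ through $\tau_{z_Jy_J}$ by (P1), we obtain
\[
\Theta=\bigl(U_0^{-1}\tau_{xz}C_0\bigr)\,(1+\eps_0)B_0^p\cdots(1+\eps_{J-1})B_{J-1}^p\,\bigl(C_J^{-1}\tau_{z_Jy_J}S_J\bigr)\,\bigl(B_0^p\cdots B_{J-1}^p\bigr)^{-1}.
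\]
By (P3), $U_0^{-1}\tau_{xz}C_0=1+O(\beta_0)$ and $C_J^{-1}\tau_{z_Jy_J}S_J=1+O(\alpha_J)$, where $\beta_0=\alpha_J=e^{-aT}$. Since $B_0^p\cdots B_{j-1}^p$ is the matrix of $\d\varphi_{t_j}$ at $p_j$, this is the required factorization.
\end{proof}

\subsection{A commutation relation}
The next proposition is the key step. Its proof compares the error $e^{-a'T}$ in Lemma \ref{lemRect} with the distortion $e^{(b-a)T}$ of the cocycle.

\begin{prop}\label{propComm}
The group $\Ad G^u$ preserves $\ft^-=\fu^-\oplus\fl\oplus\fn^+$, and $\Ad G^s$ preserves $\ft^+=\fn^-\oplus\fl\oplus\fu^+$.
\end{prop}

\begin{proof}
By symmetry it suffices to prove the first statement. By \eqref{pinch} we can fix $a'$ with $b-a<a'<a$. Let $r$ be given by Lemma \ref{lemRect}.

Put $\mathcal Y=U^-LN^+$. This set contains $G^sG^u$ and is invariant under right multiplication by $LN^+$. On the open set $N^-DN^+$ the three factors are regular functions, and $\mathcal Y$ is defined there by the equations of $U^-$ and of $L$. Clearing denominators, we find finitely many polynomials $F_\nu$ that vanish on $\mathcal Y$ and whose differentials at $1$ have common kernel $\ft^-$. Choose $d$ such that the polynomials
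\[
f_{\nu,k}(\zeta)=F_\nu\bigl(k^{-1}\exp(\zeta)\,k\bigr),\qquad \zeta\in\fu^-,\quad k\in G^u,
\]
all have degree at most $d$.

For $y\in W^s(p)$ let $n(p,y)$ be the $U^-$-component of $h(p,y)$. By Lemma \ref{lemGs}, for almost every $p$ no non-zero polynomial on $\fu^-$ vanishes at $\log n(p,y)$ for almost all $y\in W^s_r(p)$. Fix a norm on the finite-dimensional space of polynomials of degree at most $d$. Then there are $\varrho>0$ and a set $\mathcal K$ of positive measure such that for $p'\in\mathcal K$ the frame at $p'$ and its inverse have norm at most $\varrho$, and
\begin{equation}\label{norm}
\|f\|\le\varrho\,\operatorname{ess\,sup}\bigl\{|f(\log n(p',y'))|\ :\ y'\in W^s_r(p'),\ |n(p',y')|\le\varrho\bigr\}\qquad\text{if }\deg f\le d.
\end{equation}

Now fix a typical point $p$ and a typical $x\in W^u_r(p)$, and put $k=h(p,x)\in G^u$. By \eqref{product}, \eqref{equiv} and Fubini's theorem, the fourth corner $z$ satisfies $h(x,z)\in G^s$ and $h(z,y)\in G^u$ for almost every $y$. In the frame at $p$ we have $\Theta\,h(p,y)=k\,h(x,z)h(z,y)$, and so
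\begin{equation}\label{inY}
\Theta\,n(p,y)\in k\mathcal Y=k\mathcal Yk^{-1}.
\end{equation}

There are arbitrarily large $T$ with $p'=\varphi_{-T}p\in\mathcal K$. Let $y=\varphi_Ty'$, where $y'$ is a typical point of the set in \eqref{norm}. With $A=A_T(p')$ and $n'=n(p',y')$, equation \eqref{equiv} gives
\[
n:=n(p,y)=An'A^{-1}.
\]
In what follows, $o(T)$ may depend on $p$ and $x$ but not on $y'$.

By Oseledets' theorem, $|\d\varphi_{-t}X|=e^{-\lambda_it+o(T)}|X|$ for $X\in E_i(p)$ and $0\le t\le T$, and the projections onto the $E_i$ at $\varphi_{-t}p$ have norm $e^{o(T)}$. So along the orbit from $p'$ to $p$, conjugation by the forward flow expands $\Hom(E_j,E_i)$, for $i\le j$, by a factor of at most $e^{o(T)}$. In particular, the conjugate $n_t$ of $n'$ at $\varphi_{-t}p$ satisfies $|n_t^{\pm1}|\le e^{o(T)}$.

By Lemma \ref{lemRect}, $n^{-1}\Theta n$ is a product of at most $T+3$ factors $1+X$ with
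\[
X=\d\varphi_t\circ n_t^{-1}\eps\,n_t\circ\d\varphi_{-t}.
\]
By \eqref{rates}, $|X|\le e^{(b-a-a')T+o(T)}$, which is exponentially small. By the previous paragraph, the component of $X$ in $\fn^-\oplus\mathfrak d$ has norm at most $e^{-a'T+o(T)}$. If we drop these components from all factors, we obtain an element $n^+\in N^+$ close to $1$ with
\[
|n^{-1}\Theta n-n^+|\le e^{-a'T+o(T)}.
\]
Hence $n$ lies within $e^{-a'T+o(T)}$ of $\Theta n(n^+)^{-1}$, and this matrix belongs to $k\mathcal Yk^{-1}$ by \eqref{inY}. It follows that
\[
|f_{\nu,k}(\Ad_A\log n')|=|F_\nu(k^{-1}nk)|\le e^{-a'T+o(T)}.
\]

Since $A\in L$ normalizes $\fu^-$, we may apply \eqref{norm} to $f_{\nu,k}\circ\Ad_A$. All its coefficients are therefore at most $e^{-a'T+o(T)}$. Taking linear parts and using $|\Ad_A^{-1}|\le Ce^{(b-a)T}$, we get
\[
|\d_0f_{\nu,k}|\le e^{(b-a-a')T+o(T)}.
\]
Letting $T\to\infty$ shows that $\d_0f_{\nu,k}=0$ for all $\nu$, that is, $\Ad_k^{-1}\fu^-\subset\ft^-$. As $k$ normalizes $\fl\oplus\fn^+$, it preserves $\ft^-$. So does $L$. By Lemma \ref{lemGs} for unstable leaves, the same holds for all of $G^u$.
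\end{proof}

\subsection{Simplicity (proof of Theorem \ref{thLyap})}
Put
\[
\fk=\fu^-\oplus\fl\oplus\fu^+=\ft^-\cap\ft^+.
\]
By Proposition \ref{propComm}, $[\fu^+,\fu^-]$ is contained in $\ft^-$ and in $\ft^+$. Hence $\fk$ is a Lie algebra. It is spanned by Lie algebras of algebraic groups, so it is the Lie algebra of a Zariski connected algebraic group $K_0$, see \cite[Section 7]{Borel}. The group $L$ normalizes $K_0$, and $K_0$ contains $U^\pm$ and a subgroup of finite index of $L$. So $K=LK_0$ is an algebraic group with Lie algebra $\fk$ that contains $G^s$ and $G^u$.

Our frame defines a measurable $K$-structure $s$ on $E^u$. It is preserved by transport between almost all pairs of points on a weak leaf. Fix a typical $p$. For $q^+\ne p^-$ define $s_p(q)$ by transporting $s(p)$ along $W^u(p)$ and then along $W^{cs}(q)$. Then $s_p$ is continuous and parallel along $W^{cs}$, and by \eqref{product} it equals $s$ almost everywhere. Since $\mu$ has full support, the $s_p$ agree on overlaps and define a continuous $K$-structure over $SM$. Exchanging the roles of the two foliations yields the same structure, so it is parallel along $W^{cu}$ as well.

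Thus the holonomy group is conjugate to a subgroup of $K$. Theorem \ref{thHol} gives $\fk=\gl(m,\Real)$, and therefore
\[
\fl=\mathfrak d=\gl(m_1,\Real)\oplus\dots\oplus\gl(m_l,\Real).
\]
Since $L$ is amenable, it has no closed subgroup $\operatorname{SL}(m_i,\Real)$ with $m_i\ge2$. Hence all $m_i=1$, and $\fl$ consists of all diagonal matrices. \qed

\section{Geodesic flows with $C^2$ splitting}\label{secC2}

When the splitting is $C^2$, the Kanai connection has a curvature tensor. It is only continuous, so we cannot differentiate it as in \cite{Kanai,FK,BFL}. We will use Theorem \ref{thLyap} to show that the second Bianchi identity is an elliptic system for it.

\begin{theorem}\label{thC2}
Let $M$ be a closed connected Riemannian manifold of dimension at least three with strictly $1/4$-pinched negative curvature. If $E^u$ is of class $C^2$, then $M$ has constant curvature.
\end{theorem}

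\begin{proof}
By the flip, $E^s$ is also $C^2$. So $\nabla$ is $C^1$, and its curvature $R$ is continuous and flow-invariant. By flatness along weak leaves, its only components are the $R(x,y)$ with $x\in E^u$ and $y\in E^s$. The torsion $\d\theta\otimes\xi$ is parallel and is annihilated by $\xi$, so the first Bianchi identity holds without torsion terms. It says that $\d\theta(R(x,y)x',y')$ is symmetric in $x,x'\in E^u$ and in $y,y'\in E^s$. We identify $R$ with the polynomial
\[
P(x,y)=\d\theta(R(x,y)x,y)
\]
of bidegree $(2,2)$.

Suppose that the curvature of $M$ is not constant. We apply Theorem \ref{thLyap} to the Liouville measure and use the coordinates $x_i,y_i$ given by the frame and its dual. By (H), $P$ is almost everywhere equal to a constant polynomial $P_*$ that is invariant under positive diagonal matrices. Thus
\begin{equation}\label{Pstar}
P_*=\tfrac12\sum_{i,j}c_{ij}u_iu_j,\qquad u_i=x_iy_i,\qquad c_{ij}=c_{ji}.
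\end{equation}
We need three lemmas. The first is known, compare \cite{BFL,Ham}, and has a short proof in our situation.

\begin{lem}\label{lemEinstein}
The Ricci form $\rho=\tr(R|_{E^u})$ is a constant multiple of $\d\theta$. Consequently, $c_{jj}+\sum_kc_{jk}$ does not depend on $j$.
\end{lem}

\begin{proof}
We have $\rho=\d\alpha$, where $\alpha$ is a $C^1$ connection form of the trivial line bundle $|\Lambda^mE^u|$. Choose $\lambda\in\Real$ such that $\beta=\alpha-\lambda\theta$ satisfies $\int\beta\wedge\d\theta^m=0$, and put $\sigma=\d\beta$. This form is flow-invariant and annihilated by $\xi$. By ergodicity, $\sigma^j\wedge\d\theta^{m-j}=e_j\,\d\theta^m$ with constants $e_j$. For $0\le j<m$, Stokes' theorem, applied to smooth approximations of $\beta$, gives
\[
e_{j+1}\int\theta\wedge\d\theta^m=\int\beta\wedge\sigma^j\wedge\d\theta^{m-j}=e_j\int\beta\wedge\d\theta^m=0.
\]
By (H), $\sigma(x,y)=\sum s_iu_i$ almost everywhere. The $e_j$ are non-zero multiples of the elementary symmetric functions of the $s_i$, so $\sigma=0$. The last statement follows from
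\[
4\rho(x,y)=\sum_k\partial_{x_k}\partial_{y_k}P_*=\sum_j\Bigl(c_{jj}+\sum_kc_{jk}\Bigr)u_j.\qedhere
\]
\end{proof}

\begin{lem}\label{lemOrbit}
The orbit $\mathcal O=\GL(m,\Real)\cdot P_*$ is closed. Its tangent spaces contain no non-zero polynomial $\ell(x)^2q(y)$ with $\ell$ linear and $q$ quadratic.
\end{lem}

\begin{proof}
By the Iwasawa decomposition, $\mathcal O=\operatorname{O}(m)N^+\cdot P_*$. Orbits of unipotent groups in linear representations are closed, so $\mathcal O$ is closed.

For the second statement it suffices to consider the tangent space at $P_*$. It consists of the polynomials
\begin{equation}\label{tangent}
\sum_{i\ne j}a_{ij}\,x_jy_i\sum_k(c_{ik}-c_{jk})u_k,\qquad a_{ij}\in\Real.
\end{equation}
The summands for different pairs $(i,j)$ have different non-zero weights under the diagonal group. Suppose that \eqref{tangent} equals $\ell(x)^2q(y)\ne0$. The only monomials in \eqref{tangent} that are divisible by $x_j^2$ are the $x_j^2y_jy_i$ with $i\ne j$. So if $x_j$ occurs in $\ell$, then $q=y_j\sum_{i\ne j}q_iy_i$.

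If two variables $x_j,x_k$ occurred in $\ell$, then $q$ would be a multiple of $y_jy_k$, and $\ell^2q$ would contain the monomial $u_ju_k$ of weight zero. Hence we may assume $\ell=x_j$. Choose $i$ with $q_i\ne0$. Comparing weights gives $\sum_k(c_{ik}-c_{jk})u_k=\delta u_j$ with $\delta\ne0$. In particular $c_{ii}=c_{ij}=c_{jj}+\delta$, and so
\[
\Bigl(c_{ii}+\sum_kc_{ik}\Bigr)-\Bigl(c_{jj}+\sum_kc_{jk}\Bigr)=2\delta\ne0.
\]
This contradicts Lemma \ref{lemEinstein}.
\end{proof}

\begin{lem}\label{lemPar}
The tensor $R$ is parallel along admissible curves.
\end{lem}

\begin{proof}
Since $R$ is continuous and $\mathcal O$ is closed, $R$ lies in $\mathcal O$ at every point and in every frame. Use the chart $H_p$ and a parallel frame on an unstable leaf, and let $Y$ be a parallel section of $E^s$ over it. Translating a small loop $\gamma\subset W^u(p)$ in a $C^2$ foliation chart of $W^{cu}$, we obtain a family of loops in weak unstable leaves whose variation field is $Y$ modulo $TW^{cu}$. All these loops have trivial holonomy. Differentiation gives
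\[
\int_\gamma R(\dot\gamma,Y)=0,
\]
which is the second Bianchi identity in integrated form.

Hence there is a $C^1$ map $w:E^u_p\to\Hom(E^s_p,\End E^u_p)$ with $\d w=R\in\mathcal O$. By the symmetries of curvature tensors, a tangent vector of $\mathcal O$ that has rank one as a linear map on $E^u_p$ is of the form $\ell(x)^2q(y)$. So Lemmas \ref{lemOrbit} and \ref{lemReg} show that $R$ is smooth along unstable leaves.

Its covariant derivative in the direction of $E^u$ is a measurable flow-invariant tensor field. By (H) it is almost everywhere fixed by $L$, and hence by the positive scalars. These act on it with weight $-1$, so it vanishes almost everywhere. Thus $R$ is parallel along almost all unstable leaves, and by continuity along all of them. The same argument applies to stable leaves, and $R$ is parallel along orbits by invariance.
\end{proof}

We can now finish the proof of the theorem. By Lemma \ref{lemPar} and Theorem \ref{thHol}, the polynomial $P$ is invariant under $\GL(m,\Real)$. So it is a multiple of $\d\theta(x,y)^2$, and
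\begin{equation}\label{proj}
R(x,y)x\in\Real x\qquad\text{for all } x\in E^u,\ y\in E^s.
\end{equation}

Let $p^-\ne q^-$, and let $x(s)$ be a sufficiently short straight segment in $E^u_p\setminus\{x_0\}$, parametrized affinely. Join $p$ to $q$ by a smooth path $q_t$, $0\le t\le1$, such that $q_t^-$ avoids all the points $\chi_p(x(s))$. Let $\gamma(s,t)$ be the point of $W^u(q_t)$ with forward end point $\chi_p(x(s))$. The map $\gamma$ is $C^2$, and by (P2) the field $X=\partial_s\gamma\in E^u$ is parallel in $t$. Differentiating this linear equation with respect to $s$ and using \eqref{proj}, we get
\[
\nabla_t\nabla_sX=R(\partial_t\gamma,X)X\in\Real X.
\]
Since $\nabla_sX=0$ for $t=0$, it follows that $\nabla_sX\in\Real X$ for $t=1$. This means that $\psi_{qp}(x(s))$ is a straight segment.

Consequently $\psi_{qp}$ maps every line that misses $x_0$ injectively into a line, and hence strictly monotonically. By \eqref{limit}, however, both ends of the line tend to $y_0$. This contradiction proves the theorem.
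\end{proof}

\end{document}
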